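\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}\newcommand{\Sp}{\mathbb S}
\newcommand{\cM}{\mathcal M}\newcommand{\cC}{\mathcal C}
\newcommand{\Per}{\mathrm{Per}}\newcommand{\id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\renewcommand{\thepart}{\Alph{part}}

\title{Which measurable dynamical systems are diffeomorphisms?\\ Realisation on $\Sp^3\times\Sp^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
B\'eguin, Crovisier and Le Roux asked which measurable dynamical systems are isomorphic, for all invariant measures at once, to homeomorphisms of manifolds. We answer this question, and its $C^\infty$ counterpart, for systems with finitely many periodic points of each period. The continuous problem is governed by a compactness condition on the set of invariant measures. The smooth problem requires in addition a uniform convergence of entropy. In both cases the single manifold $\Sp^3\times\Sp^1$ suffices.

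In particular: \emph{a system without periodic points is isomorphic to a $C^\infty$ diffeomorphism of a closed manifold if and only if it is isomorphic to a subshift}, and \emph{every Kupka-Smale $C^\infty$ diffeomorphism, in any dimension, is isomorphic to a $C^\infty$ diffeomorphism of $\Sp^3\times\Sp^1$}. Examples show that the two conditions do not reduce to the classical obstructions.
\end{abstract}

\section{Introduction}

\subsection{The realisability question}

In this paper a \emph{measurable system} $(X,T)$ is a Borel automorphism of a standard Borel space. We write $\cM(X)$ for its set of invariant probability measures. An invariant Borel set is \emph{full} if it has measure $1$ for all of them. Following \cite{BCL1}, two systems are \emph{isomorphic} if their restrictions to some full sets are conjugate by a Borel bijection. An isomorphism thus matches all the invariant measures simultaneously, and preserves the number of periodic orbits of each period. A \emph{compact system} is a homeomorphism of a non-empty compact metric space.

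Question 1 of \cite{BCL1} asks whether every measurable system is isomorphic to a homeomorphism of a manifold. We take the manifolds to be closed. Several partial results are known.
\begin{itemize}
\item[--] The Denjoy-Rees technique realises the product of a uniquely ergodic aperiodic homeomorphism of a manifold with any Cantor system \cite{BCL1}. It also realises on $\TT^2$ any ergodic system with an irrational eigenvalue \cite{BCL2}.
\item[--] For $C^\infty$ diffeomorphisms there is a classical obstruction: the entropy is finite and some measure maximises it (Newhouse \cite{New}). Surface diffeomorphisms are much more constrained. By Katok \cite{Kat}, positive entropy forces horseshoes, and Boyle and Buzzi \cite{BB} showed that these maps are isomorphic to Markov shifts once the measures of zero entropy are neglected.
\item[--] In dimension at least three, Lin and Tian \cite{LT} recently built $C^\infty$ diffeomorphisms whose invariant measures live on a Toeplitz subshift and on an infinite set of fixed points. This disproves Katok's intermediate entropy conjecture. Because of the fixed points, the diffeomorphism is not isomorphic to the subshift.
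\end{itemize}

\subsection{Realising measurable systems as homeomorphisms and diffeomorphisms}

Our criterion involves only the measurable structure.

\begin{defi}
A \emph{generating sequence} for $(X,T)$ is an increasing sequence $(P_k)_{k\ge1}$ of finite Borel partitions whose iterates separate the points of a full set. A \emph{cylinder} is a finite intersection of iterates of atoms of the $P_k$.
\begin{itemize}
\item[--] The sequence is \emph{compact} if $\cM(X)$ is non-empty and compact for the topology of convergence on every cylinder.
\item[--] It has \emph{uniform entropy} if $\sup_{\mu\in\cM(X)}\big(h(\mu)-h(\mu,P_k)\big)\to0$ as $k\to\infty$.
\end{itemize}
\end{defi}

\begin{theo}\label{t.main}
Let $(X,T)$ be a measurable system with finitely many periodic points of each period.
\begin{enumerate}
\item It is isomorphic to a homeomorphism of a closed manifold if and only if it has a compact generating sequence.
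\item It is isomorphic to a $C^\infty$ diffeomorphism of a closed manifold if and only if it has a compact generating sequence with uniform entropy.
\end{enumerate}
In both cases the manifold can be taken to be $\Sp^3\times\Sp^1$.
\end{theo}

No bound is imposed on the growth of the number of periodic points. The hypothesis therefore holds for Kupka-Smale diffeomorphisms, hence for generic ones. As long as one looks only at invariant measures, nothing new happens above dimension four:

\begin{coro}\label{c.four}
Every $C^\infty$ diffeomorphism of a closed manifold with finitely many periodic points of each period is isomorphic to a $C^\infty$ diffeomorphism of $\Sp^3\times\Sp^1$.
\end{coro}

Without periodic points, the smooth criterion takes a simpler form. Subshifts are always over finite alphabets.

\begin{coro}\label{c.subshift}
For a measurable system without periodic points, the following are equivalent:
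\begin{enumerate}
\item it is isomorphic to a $C^\infty$ diffeomorphism of a closed manifold;
\item it is isomorphic to a subshift;
\item it has a finite Borel partition $P$, whose iterates separate the points of a full set, such that the laws of the $P$-process under the invariant measures form a non-empty weak$^*$ closed set.
\end{enumerate}
\end{coro}

\subsection{Are there hidden obstructions?}

For countably many ergodic measures, Newhouse's theorem is the only obstruction.

\begin{coro}\label{c.countable}
A non-empty countable family of aperiodic ergodic systems is, up to isomorphism and with multiplicities, the family of all the ergodic measures of a $C^\infty$ diffeomorphism of a closed manifold if and only if the entropies of its members have a finite maximum.
\end{coro}

A family with one member gives a uniquely ergodic $C^\infty$ diffeomorphism, for instance a Bernoulli one. Compare with Herman's question on strict ergodicity and positive entropy \cite[p.~141]{Kat}; our examples are not minimal.

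With uncountably many ergodic measures, new obstructions appear. Fix a Cantor set $K\subset(0,1)$ such that $K\cup\{1\}$ is linearly independent over $\mathbb Q$. For a non-empty Borel set $B\subset K$, let $X_B$ be the system $(\alpha,x)\mapsto(\alpha,x+\alpha)$ on $B\times\TT^1$.

\begin{theo}\label{t.examples}
\begin{enumerate}
\item If $B$ is $\sigma$-compact, then $X_B$ is isomorphic to a $C^\infty$ diffeomorphism of $\Sp^3\times\Sp^1$. Otherwise it is not isomorphic to any compact system.
\item There is a homeomorphism of $\Sp^3\times\Sp^1$ with no periodic point, finite entropy and a measure of maximal entropy, which is not isomorphic to any $C^\infty$ diffeomorphism of a closed manifold.
\end{enumerate}
\end{theo}

So Question 1 of \cite{BCL1} has a negative answer, even for aperiodic systems of zero entropy which have invariant measures.

\subsection{A more general statement}

The geometric half of theorem~\ref{t.main} needs no assumption on periodic points. Say that a compact system $Z$ is \emph{realised} by a homeomorphism $f$ if $f$ has a compact invariant set which is topologically conjugate to $Z$ and carries every $f$-invariant probability measure. Then $f$ is isomorphic to $Z$.

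\begin{theo}\label{t.plug}
\begin{enumerate}
\item Every homeomorphism of a non-empty compact subset of $\RR^m$ is realised by a homeomorphism of $\Sp^{2m+1}\times\Sp^1$.
\item Let $A$ be a finite alphabet and $\sigma$ the shift. Every non-empty compact subset of $A^\ZZ\times[0,1]$ invariant under $\sigma\times\id$ is realised by a $C^\infty$ diffeomorphism of $\Sp^3\times\Sp^1$.
\end{enumerate}
\end{theo}

Hence an arbitrary measurable system is isomorphic to a homeomorphism of a closed manifold if and only if it is isomorphic to a finite-dimensional compact system.

Two problems remain open. We do not know whether dimension three suffices in theorem~\ref{t.main}; dimension two does not suffice for item 2, by Katok's theorem. Nor do we have a smooth criterion for systems with infinitely many points of some period. Note also that our invariant measures are singular. Realisation with a smooth invariant volume is a different problem, for which a counterexample has been announced \cite{OAI}.

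\subsection{Outline of the construction}

\paragraph{From a compact set of measures to a compact system.} We replace the stretches of orbit which have wrong statistics by good ones, and store what has been erased. This is the principle of the Jewett-Krieger theorem \cite{Kri1}, and of Downarowicz's realisation of closed faces without periodic measures \cite{Dow}. We cut the orbits only near the bad stretches. No Rokhlin tower is needed, so periodic measures are allowed.

\paragraph{From a compact system to a finite alphabet.} We use Krieger's markers \cite{Kri2}. The closest result is Burguet's isomorphic symbolic extension \cite{Bur}; see also \cite{BD}. It requires a control on the growth of periodic points. We avoid this by letting periodic orbits of the same period merge, and restoring them afterwards at different values of a parameter $t\in[0,1]$.

\paragraph{From a finite alphabet to a manifold.} As in \cite{LT}, we put the symbolic system in a horseshoe and add a drift in the $t$ direction. We do this for a flow, and obtain a plug in the spirit of Wilson \cite{Wil}. The orbits which cross the plug are mixed in an uncontrolled way, so the plug does not have matching ends. However, we can make it trap an open set in the future and another in the past. The traps are non-autonomous versions of the wandering domains of Colli and Vargas \cite{CV}. Since a sphere is the union of two balls, the two ends can then be glued so that every orbit is trapped after at most two crossings. A last trick turns the flow into a diffeomorphism.

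\subsection{Structure of the paper}

Section~\ref{s.nec} proves that the conditions of theorem~\ref{t.main} are necessary. Parts A, B and C carry out the three steps above. The theorems are assembled in section~\ref{s.proofs}, and the examples are treated in the appendix. Logarithms are in base $2$, and ``period'' of a point means least period.

\section{Necessity of the conditions}\label{s.nec}

\begin{prop}\label{p.nec}
A homeomorphism $f$ of a closed manifold $M$ with countably many periodic points has a compact generating sequence. If $f$ is a $C^\infty$ diffeomorphism, the sequence can be chosen with uniform entropy.
\end{prop}

\begin{proof}
The first part is the small boundary property (see \cite{Kul}); we recall the argument. Let $d=\dim M$. Consider integers $i_0,\dots,i_d$ and a closed ball $D$ whose images $f^{i_j}(D)$ are pairwise disjoint. A continuous map $D\to\RR^{d+1}$ can be approximated by maps which omit $0$. By Tietze's theorem, the $\phi\in C(M)$ such that $(\phi\circ f^{i_j})_{j}$ omits $0$ on $D$ therefore form a dense open set.

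Let $D$ range over a countable basis. We find that a generic $\phi$ vanishes at no more than $d$ points of any orbit, and at no periodic point. By Poincar\'e recurrence, $\{\phi=0\}$ is then null for every invariant measure.

Take a sequence $(\phi_j)$ of such functions which is dense in $C(M)$. Let $P_k$ be generated by the sets $\{\phi_j>0\}$, $j\le k$. The diameter of $P_k$ tends to $0$. Each cylinder has a null boundary, so its measure is a weak$^*$ continuous function on $\cM(M)$. Thus $(P_k)$ is a compact generating sequence.

Bowen \cite{Bow} proved that $h(\mu)\le h(\mu,P)+h^*(\eps)$ for every invariant $\mu$ and every partition $P$ of diameter at most $\eps$, where $h^*(\eps)$ is the tail entropy at scale $\eps$. Buzzi \cite{Buz} proved that $h^*(\eps)\to0$ as $\eps\to0$ if $f$ is $C^\infty$. This gives the second part.
\end{proof}

\part{Construction of a compact model}

\section{Replacing the bad stretches}

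\begin{prop}\label{p.A}
A system $X$ with a compact generating sequence $(P_k)$ is isomorphic to a zero-dimensional compact system $Z$. If $(P_k)$ has uniform entropy, then $Z$ has an increasing sequence of clopen partitions which separates points and has uniform entropy.
\end{prop}

\subsection{The codes $y^k$}

A \emph{code} is an equivariant Borel map $y$ from a full subset of $X$ to a full shift. It is \emph{regular} if, for every $\eps>0$, the symbol $y_0$ agrees with a function of finitely many cylinders outside a set which has measure less than $\eps$ for every $\mu\in\cM(X)$. For a regular code, $\mu\mapsto y_*\mu$ is continuous. Finite-window functions of regular codes are regular. So are limits of regular codes, when the convergence holds in probability uniformly in $\mu$.

Let $\cC_0$ be a point, and
\[
\cC_k=\cC_{k-1}\times P_k\times(\cC_{k-1}\sqcup\{\square\})\times\{0,1\}.
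\]
We see an element of $\cC_k$ as a column with $k$ rows. Its $k$-th row consists of a \emph{label} in $P_k$, a \emph{store} and a bit. A position at which this bit equals $1$ is a \emph{$k$-cut}, or a cut of \emph{level} $k$. Let $\Omega=\varprojlim\cC_k^\ZZ$ be the space of arrays with infinitely many rows.

Fix functions $\phi_k\colon\Omega\to[-1,1]$, where $\phi_k$ depends only on the rows $<k$ and the columns $0,\dots,k-1$. We require that every continuous function $\Omega\to[-1,1]$ be the uniform limit of a subsequence. Fix also numbers $0<\eps_k\le2^{-k}$, to be specified in subsection~\ref{ss.consA}.

We will construct regular codes $y^k$ with values in $\cC_k^\ZZ$, starting from the trivial code $y^0$, and integers $R_k,L_k$ with
\[
R_1=1,\qquad L_k\ge2^{k+6}R_k,\qquad R_{k+1}=12\cdot2^kL_k .
\]
We set $m_k=\max_{\mu\in\cM(X)}\int\phi_k\circ y^{k-1}\,d\mu$.

\subsection{Hypotheses $\mathbf A_{1,2,3}$}

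\begin{itemize}
\item[$\mathbf A_1(k)$] \emph{(Nothing is lost)} The column $y^k_0(x)$ determines $y^{k-1}_0(x)$ and the atom of $P_k$ containing $x$. For every $\mu$, its rows $<k$ differ from $y_0^{k-1}(x)$ with probability at most $\eps_k$.
\item[$\mathbf A_2(k)$] \emph{(Cuts)} The $k$-cuts divide $y^k(x)$ into segments, each of which starts at a cut unless it is infinite to the left. In the rows $<k$, each segment is a piece of some sequence $y^{k-1}(x')$. Two $k$-cuts are at distance at least $L_k$. A $k$-cut is at distance more than $R_j$ from every $j$-cut with $j<k$.
\item[$\mathbf A_3(k)$] \emph{(Averages)} For every $x$ and every finite interval $I\subset\ZZ$,
\[
\sum_{i\in I}\phi_k(\sigma^iy^k(x))\le(m_k+2^{1-k})|I|+10L_k .
\]
\end{itemize}

\subsection{Consequences of hypotheses $\mathbf A_{1,2,3}$}\label{ss.consA}

Call a position \emph{safe} in $y^n(x)$ if, for all $j\le n$, it is at distance more than $R_j$ from every $j$-cut.

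\begin{lemma}\label{l.cuts}
Assume $\mathbf A_2(k)$ for $k\le n$. In $y^n(x)$, two cuts of levels $\ge j$ are at distance at least $R_j$. Moreover, there is $\ell_n$, independent of $x$, such that more than two thirds of the positions of any interval of length at least $\ell_n$ are safe.
\end{lemma}

\begin{proof}
The first claim follows by induction on $n$. If one of the two cuts has level $n$, or if an $n$-cut separates them, use $\mathbf A_2(n)$. Otherwise both lie in a piece of some $y^{n-1}(x')$.

The same induction shows that two $j$-cuts with no higher cut between them are at distance at least $L_j$. An interval of length $\ell$ thus contains at most $\ell/L_j+\ell/R_{j+1}+2\le2\ell/L_j+2$ cuts of level $j$. The number of unsafe positions in it is at most $\ell\sum_j6R_j/L_j+O(1)\le\ell/10+O(1)$, where the constant depends only on $n$.
\end{proof}

\begin{proof}[Proof of proposition~\ref{p.A}, assuming $\mathbf A_{1,2,3}(k)$ for all $k$]
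By $\mathbf A_1$ and the Borel-Cantelli lemma, the limit $y=\lim y^k$ exists in $\Omega$ on a full set $X_0$. We may assume that on $X_0$ each column of $y$ agrees in its first $k$ rows with that of $y^k$, for all large $k$, and that the iterates of the $P_k$ separate the points of $X_0$. Then $y$ is injective on $X_0$ by $\mathbf A_1$. Any finite number of rows of $y$ form a regular code. Hence $\mathcal K=y_*\cM(X)$ is compact and convex.

Let $Z$ be the closure of $y(X_0)$, and let $\nu\in\cM(Z)$. A finite block of an element of $Z$ occurs in some $y^n(x)$, with $n$ arbitrarily large. By $\mathbf A_2$, its first $k$ rows are a concatenation of pieces of sequences $y^k(x')$, joined at cuts of level $>k$. These cuts are $R_{k+1}$ apart. Apply $\mathbf A_3(k)$ to each piece. The additive error is at most $10L_k+2k\le12L_k$ per piece, so
\[
\int\phi_k\,d\nu\le m_k+2^{1-k}+\frac{12L_k}{R_{k+1}}
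\le\max_{\nu'\in\mathcal K}\int\phi_k\,d\nu'+2k\sum_{j\ge k}\eps_j+3\cdot2^{-k}.
\]
Passing to subsequences gives $\int\phi\,d\nu\le\max_{\nu'\in\mathcal K}\int\phi\,d\nu'$ for every continuous $\phi$. By the Hahn-Banach theorem, $\nu\in\mathcal K$. The set $y(X_0)$ is Borel by the Lusin-Souslin theorem, and we have just seen that it is full in $Z$. So $y$ is an isomorphism.

Let $Q_k$ be the partition of $Z$ by the first $k$ rows of the column $0$. It determines $P_k$ outside a set of measure at most $\sum_{j>k}\eps_j$. We choose the $\eps_j$ so small that Fano's inequality gives $H_\mu(P_k\mid y^{-1}Q_k)\le1/k$ for all $k$ and $\mu$. Then $h(y_*\mu,Q_k)\ge h(\mu,P_k)-1/k$, which proves the last assertion.
\end{proof}

\subsection{Construction of the $y^k$: realisation of hypotheses $\mathbf A_{1,2,3}$}

Assume that $y^{k-1}$ is constructed. Put $\phi=\phi_k\circ y^{k-1}$, $m=m_k$ and $\delta=2^{-k}$. Denote Birkhoff sums by $S_n$.

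\paragraph{Step 1. Bad positions are uniformly rare.}
Let $\psi_n=\max(S_n\phi/n-m,0)$. The functions $\mu\mapsto\int\psi_n\,d\mu$ are continuous, and non-increasing along the powers of $2$. They tend to $0$ by the ergodic theorem, because the ergodic components of $\mu$ belong to $\cM(X)$. By Dini's theorem there is $n_0$ such that $\int\psi_{n_0}\,d\mu\le\delta\eps_k/50$ for every $\mu$.

Choose a point $x^*$ such that $\lim S_n\phi(x^*)/n\le m$ and the position $0$ is safe in $w=y^{k-1}(x^*)$. Then choose $L=L_k$, larger than $2^{k+6}R_k$, $\ell_{k-1}$ and $4n_0/\delta$, and such that $S_n\phi(x^*)\le(m+\delta)n$ for all $n\ge L$.

Call a position $i$ \emph{bad} for $x$ if $S_n\phi(T^ix)>(m+\delta)n$ for some $n\in[L,2L)$. In that case
\[
S_n\psi_{n_0}(T^ix)\ge S_n\phi(T^ix)-2n_0-mn\ge\delta L/2 .
\]
Let $E$ be the set of points with a bad position in $[-10L,10L]$. On $E$ we have $\sum_{|j|\le12L}\psi_{n_0}\circ T^j\ge\delta L/2$. Markov's inequality gives $\mu(E)\le\eps_k<1$ for every $\mu$.

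\paragraph{Step 2. Definition of $y^k$.}
A \emph{cluster} is a maximal set of bad positions whose successive gaps are at most $10L$. On a full set, orbits leave $E$ infinitely often in both directions, so all clusters are finite.

Consider a cluster with ends $a\le b$. Let $c_0$ be the last position $\le a$ which is safe in $y^{k-1}(x)$. Given $c_i\le b$, let $c_{i+1}$ be the first position in $[c_i+L,c_i+2L)$ such that $c_{i+1}$ is safe in $y^{k-1}(x)$ and $c_{i+1}-c_i$ is safe in $w$. It exists by lemma~\ref{l.cuts}. Stop at the first $c_r>b$.

Replace the columns $[c_i,c_{i+1})$ of $y^{k-1}(x)$ by the columns $[0,c_{i+1}-c_i)$ of $w$, and do this for every cluster. Then add the row $k$. Its labels are the $P_k$-name of $x$. Its stores contain the erased columns, and $\square$ where nothing was erased. Its cuts are the positions $c_i$.

\paragraph{Step 3. The hypotheses are satisfied.}
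The probability that an orbit stays in $E$ during $n$ consecutive times is continuous in $\mu$ and decreases to $0$. By Dini's theorem it does so uniformly. With uniformly high probability, $y^k_0$ is therefore determined by $P_k$ and a finite window of $y^{k-1}$. So $y^k$ is regular.

The column $0$ is replaced only on $E$, which gives $\mathbf A_1(k)$. We have $c_0>a-L$ and $c_r<b+2L$, so cuts coming from different clusters are more than $L$ apart. Each segment has safe ends in the sequence it comes from. This gives $\mathbf A_2(k)$.

For $\mathbf A_3(k)$, split $I$ at the $k$-cuts, and first evaluate $\phi_k$ on each part in the sequence from which that part was taken. On a complete copy of a prefix of $w$, the mean is at most $m+\delta$. An unmodified part contains no bad position. If its length is at least $L$, it splits into intervals with lengths in $[L,2L)$, so its mean is again at most $m+\delta$. At most two parts remain, each shorter than $2L$, and together they add an error of at most $8L$. Finally, evaluating $\phi_k$ in $y^k(x)$ instead changes at most $k$ terms before each cut. This adds at most $2k(|I|/L+2)\le\delta|I|+2L$. \qed

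\part{Reduction to a finite alphabet}

\section{Writing sparse messages}

\begin{prop}\label{p.B}
Let $(Z,T)$ be a zero-dimensional compact system with finitely many periodic points of each period. Assume that it has an increasing sequence $(Q_k)$ of clopen partitions which separates points and has uniform entropy. Then $Z$ is isomorphic to a compact invariant subset of $A^\ZZ\times[0,1]$, for some finite $A$. If $Z$ has no periodic point, it is isomorphic to a subshift.
\end{prop}

\subsection{The scales $N_k$}

We use the conditional variational principle \cite{DS}. For a one-block factor map $\pi$ between subshifts, it states that the maximal number of words of length $n$ above a given word grows at the exponential rate $\sup_\mu(h(\mu)-h(\pi_*\mu))$.

Put $\eta_k=2^{-k-7}/k$. After passing to a subsequence of $(Q_k)$, we may thus assume that, for $n$ large enough depending on $k$, each $Q_k$-name of length $n$ is compatible with at most $2^{\eta_kn}$ names for $Q_{k+1}$.

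Set $N_0=1$. We choose successively integers $N_k\ge4N_{k-1}$, so large that this bound holds for $n=6N_k+1$ and that inequality \eqref{e.length} below holds. Let $\Per_k$ be the finite set of points of period less than $N_k$.

\subsection{Hypotheses $\mathbf B_{1,2,3}$ and their realisation}

We need pairwise disjoint clopen neighbourhoods $U_k(a)$ of the points $a\in\Per_k$, with union $U_k$, and clopen sets $F'_k\subset F_k$, with the following properties.

\begin{itemize}
\item[$\mathbf B_1(k)$] \emph{(Small neighbourhoods)} The set $U_k(a)$ has diameter less than $1/k$, and its points have the same $Q_{k+1}$-name as $a$ on $[0,2N_k)$. The set $U_k$ is disjoint from $\Per_{k+1}\setminus\Per_k$.
\item[$\mathbf B_2(k)$] \emph{(Nesting, for $k\ge2$)} If $a\in\Per_{k-1}$, then $U_k(a)\subset U_{k-1}(a)$. Otherwise $U_k(a)\cap U_{k-1}=\emptyset$.
\item[$\mathbf B_3(k)$] \emph{(Markers)} The set $F_k$ is disjoint from its first $N_k-1$ iterates, and $Z\setminus U_k\subset\bigcup_{|i|<N_k}T^iF_k$. The set $F_k'$ contains exactly one point of each orbit in $\Per_{k+1}\setminus\Per_k$.
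\end{itemize}

Since the sets $\Per_k$ are finite, $\mathbf B_1$ and $\mathbf B_2$ are obtained inductively by taking small enough neighbourhoods.

Hypothesis $\mathbf B_3$ is Krieger's marker lemma. Cover $Z\setminus U_k$ by finitely many clopen sets, each disjoint from its first $N_k-1$ iterates. Add them one by one to $F_k$, each time discarding the points within $N_k-1$ iterates of the part already built. Every orbit in $\Per_{k+1}\setminus\Per_k$ avoids $U_k$, hence meets $F_k$. So $F_k'$ can be chosen.

A \emph{$k$-marker} of $z$ is a time $m$ such that $T^mz\in F_k$. \emph{A non-periodic point has $k$-markers for infinitely many $k$.} Indeed, otherwise $z\in U_k(a_k)$ for all large $k$. By $\mathbf B_2$ the sequence $(a_k)$ is eventually constant, and by $\mathbf B_1$ its limit is $z$.

\subsection{The code $c$}

The sequence $c(z)$ has two tracks. The first is the name of $z$ for a clopen partition which refines $Q_1$ and separates the points of $\Per_1$. The second is initially blank, and receives \emph{messages}. A message is a word made of binary digits and commas, enclosed in a pair of brackets. To each $k$-marker $m$ we attach a message \emph{of level $k$}, which records:
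\begin{itemize}
\item[--] the number $k$, and the distance from $m$ to the opening bracket of the message;
\item[--] whether $T^mz\in F'_k$;
\item[--] the $Q_k$-name of $z$ on $[m,m+2N_{k-1})$;
\item[--] the rank of the $Q_{k+1}$-name of $z$ on $[m-3N_k,m+3N_k]$ among those compatible with its $Q_k$-name on this interval.
\end{itemize}
The distance will be less than $N_k$. So the message has at most $\lambda_k=6\eta_kN_k+O(\log N_k)$ letters, where the constant does not depend on $N_k$. For large $N_k$,
\begin{equation}\label{e.length}
k(\lambda_k+2)\le2^{-k-4}N_k .
\end{equation}

We write the levels one after the other, and \emph{reserve} positions as we go. The first letter of the message attached to a $k$-marker $m$ goes to the first unreserved position $\ge m$. Each further letter goes to the first unreserved position at least $k$ beyond the previous letter. The \emph{span} of a message is the interval between its brackets. Once level $k$ is written, we reserve all positions within distance $k$ of its spans.

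Each message of level $k$ reserves at most $k(\lambda_k+2)$ new positions. Let us check by induction that its span lies in $[m,m+N_k/2)$. For $j<k$, at most $N_k/(2N_j)+2\le N_k/N_j$ messages of level $j$ reserve positions in this interval. By \eqref{e.length}, the lower levels reserve at most $N_k/16$ of its positions. This leaves more than $k\lambda_k$, as required.

The construction has two useful features.
\begin{itemize}
\item[(a)] Two letters of levels $\ge k$ are at distance at least $k$.
\item[(b)] A span contains no letter of a higher level. So spans are nested or disjoint, and every message can be read from $c(z)$ by matching brackets and ignoring the inner spans.
\end{itemize}

\subsection{Consequences: proof of proposition~\ref{p.B}}

Let $Y$ be the closure of $c(Z)$. It is a subshift.

\paragraph{1. One has $\cM(Y)=c_*\cM(Z)$.}
Let $c_k$ be the code in which only the levels $\le k$ are written. It is continuous. By (a), $c(z)$ and $c_k(z)$ differ on a $k$-separated set of positions.

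Let $\nu$ be an ergodic measure on $Y$. The prefix of length $n$ of a generic point is the prefix of some $c(z_n)$. Let $\mu$ be a limit of the empirical measures of length $n$ of the points $z_n$. For a cylinder $C$ of length $r$, both $\nu(C)$ and $\mu(c^{-1}C)$ are within $r/k$ of $\mu(c_k^{-1}C)$. Letting $k\to\infty$ gives $\nu=c_*\mu$. Taking an ergodic component, we may assume that $\mu$ is ergodic. The set $c_*\cM(Z)$ is compact and convex, as $c_*$ is the uniform limit of the continuous maps $(c_k)_*$. So it contains all of $\cM(Y)$.

\paragraph{2. The code preserves periods.}
For a point of $\Per_1$, look at the first track. For a point of $\Per_{k+1}\setminus\Per_k$, the visits to $F'_k$ occur once per period and can be read from the code.

\paragraph{3. The code is injective for the aperiodic measures.}
Let $Z'$ be the set of non-periodic points which have, for every $k$, either no $k$-marker or arbitrarily negative ones. It is an invariant Borel set, of measure $1$ for every aperiodic measure.

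Recall the theorem of Fine and Wilf: a word of length at least $p+p'$ with periods $p$ and $p'$ has period $\gcd(p,p')$. It implies:
\begin{itemize}
\item[$(\star)$] among the words of length $2N$ which have a period less than $N$, the first $2N-1$ symbols determine the last one, and the last $2N-1$ symbols determine the first one.
\end{itemize}
We claim that if $z\in Z'$ has $k$-markers, then $c(z)$ determines its $Q_{k+1}$-name. We argue by induction on $k$.

We first recover the $Q_k$-name. For $k=1$ it is given by the first track. If $z$ has $(k-1)$-markers, it is given by the induction hypothesis. Otherwise the orbit of $z$ stays in $U_{k-1}$. By $\mathbf B_1$ and $(\star)$, the $Q_k$-name is then determined by $2N_{k-1}$ consecutive symbols, and any message of level $k$ provides these.

The messages of level $k$ now give the $Q_{k+1}$-name within distance $3N_k$ of the $k$-markers. If a position $j$ is farther than this from all $k$-markers, then $T^{j-2N_k+1}z\in U_k$ by $\mathbf B_3$. By $(\star)$, the symbol at $j$ is determined by the $2N_k-1$ preceding ones. Moving to the right from each marker proves the claim.

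The claim applies for infinitely many $k$, so $c$ is injective on $Z'$.

\paragraph{4. Restoring the periodic orbits.}
By 1, 2 and 3, the aperiodic parts of $Z$ and $Y$ are isomorphic, and $Y$ has at most as many orbits of each period as $Z$. If $Z$ has no periodic point, we are done.

Otherwise, list the periods $p_1\le p_2\le\cdots$ of the missing orbits, with multiplicities. The list is finite or tends to infinity. Fix $y\in Y$ and a new symbol $*$. Let $O_p$ be the orbit of the periodic sequence $(y_1\cdots y_{p-1}*)^\infty$, whose period is $p$. Consider the closure of
\[
(Y\times\{0\})\ \cup\ \bigcup_i\big(O_{p_i}\times\{1/i\}\big).
\]
The points added by taking the closure lie at $t=0$ and contain at most one $*$. Their words without $*$ are words of $Y$. So every invariant measure at $t=0$ is carried by $Y$, and this compact system is isomorphic to $Z$. \qed

\part{Insertion of the model in a closed manifold}

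We treat the continuous and the smooth case together. In the smooth case, all maps and isotopies are $C^\infty$.

\section{Traps}

Let $g$ be a homeomorphism of $\RR^n$, isotopic to the identity by a compactly supported isotopy. Let $Y$ be a compact invariant set.

\subsection{Hypotheses $\mathbf C_{1,2,3}$}

A \emph{trap} for $(g,Y)$ consists of compact sets $D_k$ with non-empty interior, and isotopies $(H_{k,s})_{s\in[0,1]}$ starting at the identity, defined for $k\ge10$. The sets and the supports all lie in one ball, and satisfy the following.
\begin{itemize}
\item[$\mathbf C_1$] \emph{(Capture)} $H_{k,1}(g(D_k))\subset D_{k+1}$.
\item[$\mathbf C_2$] \emph{(Decay)} The map $(x,s)\mapsto H_{k,s}(x)-x$ tends uniformly to $0$. In the smooth case, its $C^r$ norm is $O(k^{-r})$ for every $r$.
\item[$\mathbf C_3$] \emph{(No new measure)} Every $g$-invariant probability measure carried by $\Lambda=\bigcap_j\overline{\bigcup_{k\ge j}D_k}$ is carried by $Y$.
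\end{itemize}
By $\mathbf C_1$ and $\mathbf C_2$ we have $g(\Lambda)\subset\Lambda$. So an ergodic measure which charges $\Lambda$ is carried by $Y$.

\subsection{Consequences of hypotheses $\mathbf C_{1,2,3}$}

\begin{prop}\label{p.C}
Let $b\ge0$, and let $Z\subset\RR^n\times[0,b]$ be a compact set invariant under $g\times\id$, whose fibres $Z_0$ and $Z_b$ are non-empty. Assume that $(g,Z_0)$ and $(g^{-1},Z_b)$ have traps. Then $Z$ is realised by a homeomorphism of $\Sp^{n+1}\times\Sp^1$, which is a $C^\infty$ diffeomorphism in the smooth case.
\end{prop}

\begin{proof}
Denote the two traps by $(D_k,H_{k,s})$ and $(D'_k,H'_{k,s})$, and their limit sets by $\Lambda$ and $\Lambda'$. Let $\Delta\subset\RR^n$ be a closed ball whose interior contains all the sets and supports involved.

\paragraph{Step 1. A slow parameter.}
Let $d(t)$ be the distance from $t$ to $[0,b]$. For $t\notin[0,b]$, put
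\[
\tau(t)=e^{1/d(t)},\qquad\omega(t)=d(t)^2e^{-1/d(t)} .
\]
Extended by $0$ on $[0,b]$, the function $\omega$ is smooth. Along the vector field $\omega\,\partial_t$, the function $\tau$ increases at unit speed for $t<0$, and decreases at unit speed for $t>b$.

Let $\beta\colon\RR\to[0,1]$ be smooth, supported in $(-\frac12,\frac12)$ and equal to $1$ on $[-\frac14,\frac14]$. When $|\tau(t)-k|\le\frac12$ with $k\ge10$, set
\[
g_t=H_{k,\beta(\tau(t)-k)}\circ g\quad(t<0),\qquad
g_t^{-1}=H'_{k,\beta(\tau(t)-k)}\circ g^{-1}\quad(t>b).
\]
Set $g_t=g$ for the other $t$ with $d(t)\le\frac12$. Using the isotopy of $g$, extend the family so that $g_t=\id$ when $d(t)\ge\frac34$.

Where $|\tau-k|\le\frac12$, each derivative of $\tau$ is bounded by a power of $k$. By $\mathbf C_2$, the map $G(x,t)=(g_t(x),t)$ is therefore a homeomorphism, and a diffeomorphism in the smooth case. It is joined to the identity by an isotopy $(G_s)$ which preserves $t$ and is supported in the interior of $\Delta\times[-1,b+1]$: first scale $\beta$ to $0$, then undo the isotopy of $g$.

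\paragraph{Step 2. The drift.}
Let $W\subset\RR^n\times\RR$ be the closure of the union of $Z$ and of the sets
\[
(D_k\cup D_{k+1})\times\{t<0:|\tau(t)-k|\le2\},\qquad
(D'_k\cup D'_{k+1})\times\{t>b:|\tau(t)-k|\le2\}.
\]
Take a smooth function $\rho_0\ge0$ whose zero set is exactly $W$, and put $\rho=\omega+\rho_0$. Then $\rho=\omega$ on $W$, and the zero set of $\rho$ is
\[
\widehat Z=Z\cup(\Lambda\times\{0\})\cup(\Lambda'\times\{b\}).
\]
By $\mathbf C_3$, every $(g\times\id)$-invariant measure carried by $\widehat Z$ is carried by $Z$.

\paragraph{Step 3. A flow on $\Sp^{n+1}\times\RR$.}
The complement of a standard $(n-1)$-sphere in $\Sp^{n+1}$ is diffeomorphic to $\RR^n\times\RR/\ZZ$. We use coordinates $(x,u)$ on it. Let $\mathcal Q=\Delta\times\RR/\ZZ\times[-1,b+1]$. Choose a smooth function $\chi$ with values in $[0,1]$, compactly supported in $\RR^n\times\RR/\ZZ\times\RR$, and equal to $1$ exactly on $\mathcal Q$. Choose a smooth function $\alpha(u)\ge0$ of integral $1$, supported in $(\frac12,1)$. Consider the vector field
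\[
V=\chi\,\big(\partial_u+\alpha(u)\rho(x,t)\,\partial_t\big)+(1-\chi)\,\partial_t
\]
on $\Sp^{n+1}\times\RR$. It equals $\partial_t$ outside a compact set, and $\partial_u$ in the box $\mathcal Q\cap\{0\le u\le\frac12\}$.

In this box, replace the orbit segments by the curves $u\mapsto G_{s(u)}(x,t)$, still parametrised by $u$. Here $s(u)$ is smooth, equal to $0$ near $u=0$ and to $1$ near $u=\frac12$. We obtain a flow $\Phi$, smooth in the smooth case, along which $t$ is non-decreasing. As long as an orbit stays in $\mathcal Q$, its return map to $\{u=0\}$ is $G$ followed by the time-one map of $\rho\,\partial_t$. In particular, the orbits through $Z\subset\{u=0\}$ form a compact set $\Sigma$, which is the suspension of $Z$.

\emph{Every $\Phi$-invariant probability measure with compact support is carried by $\Sigma$.} Indeed, the non-negative function $t\circ\Phi^s-t$, $s\ge0$, has integral zero. So $t$ is constant along the orbits in the support. Outside $\mathcal Q$ the function $t$ increases strictly, so these orbits stay in $\mathcal Q$. There they feel no drift, so they cross $\{u=0\}$ in $\widehat Z$. The measure is thus the suspension of a $(g\times\id)$-invariant measure on $\widehat Z$, and step 2 applies.

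\paragraph{Step 4. Two open sets are trapped.}
Let $J_k=\{t<0:|\tau(t)-k|\le\frac14\}$. By $\mathbf C_1$, the map $G$ sends $D_k\times J_k$ into $D_{k+1}\times J_k$. The drift then takes place inside $W$, so it adds exactly $1$ to $\tau$. Hence the return map sends $D_k\times J_k$ into $D_{k+1}\times J_{k+1}$. Consequently there is a non-empty open set of points whose forward orbits stay in $\{t<0\}$.

Fix $a$ such that $V=\partial_t$ for $|t|\ge a-1$. The backward orbit of a point with $-a<t<0$ reaches $t=-a$. Otherwise its closure would carry an invariant measure, contradicting step 3. We thus find an open ball $B^+\subset\Sp^{n+1}$ such that the orbits entering through $B^+\times\{-a\}$ never reach $t=0$.

Now reverse time, and start from the section $\{u=\frac12\}$. The backward return map is $G^{-1}$ followed by the backward drift, so the same argument applies to the second trap. It gives an open ball $B^-$ such that the backward orbits of $B^-\times\{a\}$ stay in $\{t>b\}$.

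\paragraph{Step 5. Closing up the manifold.}
Choose a diffeomorphism $\gamma$ of $\Sp^{n+1}$, isotopic to the identity, with $\gamma(\Sp^{n+1}\setminus B^-)\subset B^+$. In $\Sp^{n+1}\times[-a,a]$, glue $(p,a)$ to $(\gamma(p),-a)$. The resulting manifold $M$ is diffeomorphic to $\Sp^{n+1}\times\Sp^1$, and $\Phi$ induces a flow on it.

An orbit which travels from $t=-a$ to $t=a$ arrives outside $B^-$. It therefore re-enters through $B^+$, and never leaves again. So each orbit crosses the gluing sphere at most twice, and recurrent orbits do not cross it at all. By Poincar\'e recurrence and step 3, every invariant probability measure of the flow on $M$ is carried by $\Sigma$.

\paragraph{Step 6. From the flow to a map.}
Put $\theta=1+\eps\chi\sin^2(\pi u)$, and define
\[
f(p)=\Phi^{\theta(p)}(p).
\]
In the modified box, $\theta$ depends only on $u$. So everywhere $\theta$ is differentiable along the orbits, and for small $\eps>0$ this derivative has modulus less than $1$. Then $f$ is a bijection of each orbit, hence a homeomorphism of $M$. In the smooth case, let $V'$ be the generator of $\Phi$. We have $Df(v)=D\Phi^{\theta(p)}\big(v+d\theta(v)V'\big)$, which is invertible because $1+d\theta(V')>0$. So $f$ is a diffeomorphism.

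Let $\nu$ be an $f$-invariant probability measure. The finite measure
\[
\int_M\int_0^{\theta(p)}\delta_{\Phi^s(p)}\,ds\,d\nu(p)
\]
is $\Phi$-invariant, hence carried by $\Sigma$. Therefore $\nu(\Sigma)=1$. On $\Sigma$, the map $f$ acts on the coordinate $u$ by the circle homeomorphism $u\mapsto u+\eps\sin^2(\pi u)$, whose only invariant probability measure is $\delta_0$. So $\nu$ is carried by $\Sigma\cap\{u=0\}=Z$. On this set $\theta=1$ and $f=g\times\id$.
\end{proof}

\section{Construction of the traps: realisation of hypotheses $\mathbf C_{1,2,3}$}

\subsection{The continuous case}

\begin{proof}[Proof of item 1 of theorem~\ref{t.plug}]
Let $T$ be a homeomorphism of a compact set $Z\subset\RR^m$. We extend it by Klee's trick. Let $\xi\colon\RR^m\to\RR^m$ be a continuous extension of $T+T^{-1}$. The map $(x,y)\mapsto(y,\xi(y)-x)$ sends $(z,Tz)$ to $(Tz,T^2z)$. It is a rotation followed by a shear. Each of the two is the time-one map of a flow, which we can stop outside a large ball by multiplying its vector field by a smooth cut-off. (For the shear, the field is smooth in the coordinate that moves.) We obtain a homeomorphism $g$ of $\RR^{2m}$ with a compactly supported isotopy to the identity. The graph $Y$ of $T$ is $g$-invariant and conjugate to $Z$.

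Fix $z\in Y$, and let $D_k$ be the closed ball of radius $1/k$ about $g^k(z)$. By uniform continuity, $g(D_k)$ lies in a ball about $g^{k+1}(z)$ of radius $r_k\to0$. Let $H_{k,s}$ be a radial isotopy, supported in the concentric ball of radius $2r_k$, which contracts it into $D_{k+1}$. Since $\Lambda\subset Y$, this is a trap. The same construction works for $g^{-1}$. Apply proposition~\ref{p.C} with $b=0$.
\end{proof}

\subsection{The smooth case}

\begin{proof}[Proof of item 2 of theorem~\ref{t.plug}]
Let $Z\subset A^\ZZ\times[0,1]$ be compact and invariant. After a translation in $t$, its extreme non-empty fibres are $Z_0$ and $Z_b$.

\paragraph{Step 1. The horseshoe.}
Let $I=[0,1]$. For a large $\lambda$, choose pairwise disjoint closed intervals $I_a\subset(0,1)$ of length $1/\lambda$, indexed by $a\in A\sqcup\{+,-\}$. Let $\psi_a\colon I\to I_a$ be the increasing affine bijection. For $a\in A$, define $g$ on $I_a\times I$ by
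\[
g(\psi_a(p),q)=(p,\psi_a(q)).
\]
For a word $w=w_1\cdots w_\ell$ over $A$, write $\psi_w=\psi_{w_1}\circ\dots\circ\psi_{w_\ell}$, and let $\bar w$ be the reversed word. Then $g^\ell(\psi_w(p),q)=(p,\psi_{\bar w}(q))$. We identify a sequence $y\in A^\ZZ$ with the point
\[
\Big(\lim_\ell\psi_{y_0\cdots y_\ell}(0),\ \lim_\ell\psi_{y_{-1}\cdots y_{-\ell}}(0)\Big).
\]
On these points $g$ acts as the shift.

\paragraph{Step 2. Two tangencies.}
Fix $y\in Z_0$, with coordinates $(p_\infty,q_\infty)$. Let $e$ be the midpoint of $I_+$. On a small square about $(e,q_\infty)$, define
\[
g(e+\xi,\,q_\infty+\eta)=(p_\infty+\lambda^{-3}\eta,\ e-\lambda^{-3}\xi).
\]
This branch exchanges the stable and unstable directions, and contracts both. Its domain lies in $I_+\times I$ and its image in $I\times I_+$.

Exchanging the two coordinates turns the horseshoe branches of $g^{-1}$ into those of $g$. So we can define in the same way a branch of $g^{-1}$, using $I_-$ and a point of $Z_b$.

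We have now prescribed $g$ on finitely many disjoint rectangles, by orientation-preserving affine maps with disjoint images. By the disc theorem and isotopy extension, $g$ extends to a diffeomorphism of $\RR^2$ with a compactly supported isotopy to the identity. By symmetry and proposition~\ref{p.C}, it remains to construct a trap for $(g,Z_0)$.

\paragraph{Step 3. The trap.}
Consider the words $w^n=y_0\cdots y_{n-1}\,y_{-n}\cdots y_{-1}$, of length $2n$. Put $p_n=\psi_{w^n}(e)$ and $q_n=\psi_{\overline{w^n}}(e)$. Then $|p_n-p_\infty|\le\lambda^{-n}$ and $|q_n-q_\infty|\le\lambda^{-n}$. Write $[c\pm r]$ for $[c-r,c+r]$, and let
\[
B_n=[p_n\pm\lambda^{-3n}]\times[e\pm\lambda^{-n}].
\]
For large $n$, this rectangle follows the word $w^n$, and
\[
g^{2n}(B_n)=[e\pm\lambda^{-n}]\times[q_n\pm\lambda^{-3n}]
\]
lies in the small square of step 2. Hence
\[
g^{2n+1}(B_n)=\big[p_\infty+\lambda^{-3}(q_n-q_\infty)\pm\lambda^{-3n-3}\big]\times[e\pm\lambda^{-n-3}].
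\]
The horizontal translation by $\delta_n=p_{n+1}-p_\infty-\lambda^{-3}(q_n-q_\infty)$ sends this rectangle into $B_{n+1}$, and $|\delta_n|\le2\lambda^{-n}$.

Starting from a large $n$, let $(D_k)$ be the list
\[
B_n,\ g(B_n),\ \dots,\ g^{2n}(B_n),\ B_{n+1},\ g(B_{n+1}),\ \dots
\]
Fix a compactly supported smooth vector field equal to $\partial_p$ near $I^2$. If $D_k=g^{2n}(B_n)$, let $H_{k,s}$ be its flow at time $s\delta_n$. For the other $k$, let $H_{k,s}=\id$. Hypothesis $\mathbf C_1$ holds by construction. Hypothesis $\mathbf C_2$ holds because $k=O(n^2)$ while $\delta_n$ is exponentially small in $n$.

It remains to check $\mathbf C_3$. The itinerary of the $D_k$ through the strips $I_a\times I$ is $w^n+w^{n+1}+\cdots$. Call \emph{seams} the symbols $+$ and the middles of the words $w^n$. Between two seams we read a word of $y$, and the distance between consecutive seams tends to infinity. By $\mathbf C_1$ and $\mathbf C_2$, the forward itinerary of a point of $\Lambda$ is a limit of shifts of this sequence. It thus meets at most one seam, and from some time on all its words occur in $y$. So the $\omega$-limit set of this point lies in the orbit closure of $y$, which is contained in $Z_0$. Poincar\'e recurrence gives $\mathbf C_3$.
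\end{proof}

\section{Proof of theorem~\ref{t.main} and of its corollaries}\label{s.proofs}

\begin{proof}[Proof of theorem~\ref{t.main}]
The conditions are invariant under isomorphism, so they are necessary by proposition~\ref{p.nec}.

Conversely, assume that $X$ has a compact generating sequence. By proposition~\ref{p.A}, it is isomorphic to a zero-dimensional compact system. Such a space embeds in $\RR$, and item 1 of theorem~\ref{t.plug} gives a homeomorphism of $\Sp^3\times\Sp^1$. If the sequence has uniform entropy, we apply proposition~\ref{p.A}, then proposition~\ref{p.B}, then item 2 of theorem~\ref{t.plug}.
\end{proof}

Corollary~\ref{c.four} follows at once.

\begin{proof}[Proof of corollary~\ref{c.subshift}]
The implication $1\Rightarrow2$ follows from propositions~\ref{p.nec}, \ref{p.A} and~\ref{p.B}. For $2\Rightarrow3$, take the partition by the symbol at position $0$. Under 3, the constant sequence $P_k=P$ is compact and has uniform entropy, so theorem~\ref{t.main} gives 1.
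\end{proof}

\begin{lemma}\label{l.union}
Let $Y_0,Y_1,\dots$ be finitely or countably many subshifts without periodic points, with $h_{\rm top}(Y_i)\le h_{\rm top}(Y_0)$ for all $i$. Their disjoint union is isomorphic to a $C^\infty$ diffeomorphism of $\Sp^3\times\Sp^1$.
\end{lemma}

\begin{proof}
Let $h=h_{\rm top}(Y_0)$, and add $r>2^h$ new symbols to the alphabet of $Y_0$. For $i\ge1$, let $S_i$ consist of all concatenations of words $w*$, where $w$ is a word of $Y_0$ of length $i$ or $i+1$, and $*$ is any new symbol. This is a mixing subshift of finite type. Its entropy is at least $(ih+\log r)/(i+1)>h$.

Krieger's embedding theorem \cite{Kri2} states that a subshift without periodic points embeds in any mixing subshift of finite type of larger entropy. So we may assume $Y_i\subset S_i$. As at the end of part B, taking the closure of $(Y_0\times\{0\})\cup\bigcup_{i\ge1}(Y_i\times\{1/i\})$ adds no invariant measure. Apply theorem~\ref{t.plug}.
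\end{proof}

\begin{proof}[Proof of corollary~\ref{c.countable}]
For a $C^\infty$ diffeomorphism, the entropy is a finite upper semi-continuous function of the measure \cite{New}. So it attains its maximum at an ergodic measure. Conversely, an aperiodic ergodic system of finite entropy is isomorphic to a uniquely ergodic subshift \cite{Kri1}, and lemma~\ref{l.union} applies.
\end{proof}

\appendix
\renewcommand{\thesection}{\Roman{section}}
\part*{Appendix}

\section{Some examples: proof of theorem~\ref{t.examples}}

\subsection{Eigenvalues of a compact system}

Let $Z$ be a compact system. For $\phi\in C(Z)$, $\mu\in\cM(Z)$ and $\alpha\in\TT^1$, let $s_\phi(\mu,\alpha)$ be the mass at $\alpha$ of the spectral measure of $\phi$ with respect to $\mu$. The spectral measure depends continuously on $\mu$, so $s_\phi$ is upper semi-continuous. Hence
\[
E(\phi,j)=\{\alpha:\ s_\phi(\mu,\alpha)\ge1/j\text{ for some }\mu\in\cM(Z)\}
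\]
is compact. Moreover, $s_\phi(\mu,\alpha)$ is the average of its values on the ergodic components of $\mu$. Let $\phi$ range over a countable dense set, and $j$ over the positive integers. Then $\bigcup E(\phi,j)$ is exactly the set of $\alpha$ such that $e^{2\pi i\alpha}$ is an eigenvalue of some ergodic measure. This set is therefore $\sigma$-compact.

\subsection{Families of rotations}

The ergodic measures of $X_B$ are the rotations by the elements of $B$. By independence, $\ZZ\alpha$ meets $K$ modulo $1$ only at $\alpha$. So if $X_B$ is isomorphic to a compact system, then $B=K\cap\bigcup E(\phi,j)$ is $\sigma$-compact.

Conversely, suppose first that $B$ is compact. Partitions into products of clopen subsets of $B$ and arcs with rational ends give a compact generating sequence. All entropies vanish, so $X_B$ is isomorphic to a subshift of zero entropy without periodic points. A $\sigma$-compact subset of a Cantor set is a countable disjoint union of compact sets. Lemma~\ref{l.union} completes the proof of item 1.

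\subsection{A homeomorphism with no smooth model}

Let $(\alpha_n)_{n\ge1}$ be a dense sequence of distinct points of $K$. Let $\beta_n$ be a Bernoulli measure of entropy $2^{-n}$ on $\{0,1\}^\ZZ$. On $K\times\TT^1\times\prod_n\{0,1\}^\ZZ$, consider the product of the map of $X_K$ with the shifts, and the ergodic measures
\[
\mu_\alpha=\delta_\alpha\times\mathrm{Leb}\times\prod_n\beta_{n,\alpha}.
\]
Here $\beta_{n,\alpha}=\beta_n$ if $\alpha\ne\alpha_n$, and $\beta_{n,\alpha_n}$ is the Dirac mass at the zero sequence. Let $X$ be the set of points $(\alpha,x,(y^{(n)})_n)$ which are generic for $\mu_\alpha$.

The ergodic measures of $X$ are the $\mu_\alpha$. They are aperiodic, and the eigenvalues of $\mu_\alpha$ are given by $\ZZ\alpha$. The entropy of $\mu_\alpha$ is $1-2^{-n}$ if $\alpha=\alpha_n$, and $1$ for all other $\alpha$.

Consider the clopen subsets of $K$, the arcs of $\TT^1$ with rational ends, and the sets $\{\alpha\in C,\ y^{(n)}_0=1\}$, where $C$ is clopen and $\alpha_n\notin C$. These countably many sets define a generating sequence. The $\mu_\alpha$-measure of each cylinder is continuous in $\alpha$. So $\cM(X)$ is a continuous image of the set of probability measures on $K$, and the sequence is compact. By theorem~\ref{t.main}, $X$ is isomorphic to a homeomorphism of $\Sp^3\times\Sp^1$. It has no periodic point, and its maximal entropy $1$ is attained.

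Suppose that $X$ is isomorphic to a $C^\infty$ diffeomorphism of a closed manifold. We keep the notation $\mu_\alpha$ for its ergodic measures. The sets $E(\phi,j)$ cover $K$. By Baire's theorem, one of them contains a neighbourhood in $K$ of some $\alpha_n$. In this neighbourhood, choose points $\alpha^i\to\alpha_n$ which do not belong to the sequence $(\alpha_m)$.

The only ergodic measure with an eigenvalue at $\alpha^i$ is $\mu_{\alpha^i}$. Hence $s_\phi(\mu_{\alpha^i},\alpha^i)\ge1/j$. A weak$^*$ limit $\nu$ of these measures satisfies $s_\phi(\nu,\alpha_n)\ge1/j$, so it gives positive weight to the ergodic component $\mu_{\alpha_n}$. Thus $h(\nu)<1$. But $h(\mu_{\alpha^i})=1$ for all $i$, which contradicts the upper semi-continuity of entropy \cite{New}. This proves item 2. \qed

\begin{thebibliography}{BCL2}\small
\bibitem[BCL1]{BCL1} F. B\'eguin, S. Crovisier, F. Le Roux, Construction of curious minimal uniquely ergodic homeomorphisms on manifolds: the Denjoy-Rees technique. \emph{Ann. Sci. \'Ecole Norm. Sup.} 40 (2007), 251--308.
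\bibitem[BCL2]{BCL2} F. B\'eguin, S. Crovisier, F. Le Roux, Realisation of measured dynamics as uniquely ergodic minimal homeomorphisms on manifolds. arXiv:0807.3260.
\bibitem[Bow]{Bow} R. Bowen, Entropy-expansive maps. \emph{Trans. Amer. Math. Soc.} 164 (1972).
\bibitem[BB]{BB} M. Boyle, J. Buzzi, The almost Borel structure of surface diffeomorphisms, Markov shifts and their factors. arXiv:1409.7330.
\bibitem[Bur]{Bur} D. Burguet, Embedding asymptotically expansive systems. arXiv:1504.06559.
\bibitem[BD]{BD} D. Burguet, T. Downarowicz, Uniform generators, symbolic extensions with an embedding, and structure of periodic orbits. arXiv:1705.08829.
\bibitem[Buz]{Buz} J. Buzzi, Intrinsic ergodicity of smooth interval maps. \emph{Israel J. Math.} 100 (1997).
\bibitem[CV]{CV} E. Colli, E. Vargas, Non-trivial wandering domains and homoclinic bifurcations. \emph{Ergodic Theory Dynam. Systems} 21 (2001).
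\bibitem[Dow]{Dow} T. Downarowicz, Faces of simplexes of invariant measures. \emph{Israel J. Math.} 165 (2008).
\bibitem[DS]{DS} T. Downarowicz, J. Serafin, Fiber entropy and conditional variational principles in compact non-metrizable spaces. \emph{Fund. Math.} 172 (2002).
\bibitem[Kat]{Kat} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms. \emph{Publ. Math. IH\'ES} 51 (1980).
\bibitem[Kri1]{Kri1} W. Krieger, On unique ergodicity. \emph{Proc. Sixth Berkeley Symposium}, vol.~II (1972).
\bibitem[Kri2]{Kri2} W. Krieger, On the subsystems of topological Markov chains. \emph{Ergodic Theory Dynam. Systems} 2 (1982).
\bibitem[Kul]{Kul} J. Kulesza, Zero-dimensional covers of finite dimensional dynamical systems. \emph{Ergodic Theory Dynam. Systems} 15 (1995).
\bibitem[LT]{LT} W. Lin, X. Tian, Realizing prescribed entropy functions by smooth diffeomorphisms of closed manifolds of dimension at least three. arXiv:2608.15825.
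\bibitem[New]{New} S. Newhouse, Continuity properties of entropy. \emph{Ann. of Math.} 129 (1989).
\bibitem[OAI]{OAI} OpenAI, A zero-entropy system without a smooth positive-volume model. Preprint (2026), github.com/openai/math.
\bibitem[Wil]{Wil} F. W. Wilson, On the minimal sets of non-singular vector fields. \emph{Ann. of Math.} 84 (1966).
\end{thebibliography}

\end{document}
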